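\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\oX}{\mathring{\mathbf X}}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\K}{\mathcal K}
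\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\af}{\mathfrak a}
\newcommand{\pa}[1]{\langle #1\rangle}
\newcommand{\RsHom}{R\mathcal Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Helgason conjecture for spherical varieties]{The Helgason conjecture for spherical varieties.\\ Plane waves and global characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a connected reductive complex algebraic group, $\bX$ a quasi-affine homogeneous spherical $\bG$-variety, and $X$ the real locus of an arbitrary real form of $\bX$. We prove Helgason's conjecture for $X$ at all non-resonant eigenvalues: each joint eigenfunction of the invariant differential operators is the Poisson transform of a unique hyperfunction on a real flag manifold. In a range which includes the dominant integral eigenvalues, where this statement fails, we identify the eigenspace over any open subset of $X$ with a cohomology group of complex plane waves. For symmetric varieties this range contains every eigenvalue. For split forms, we attach a global character to every eigenvalue and compute it by a fixed point formula.
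\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G/K$ be a Riemannian symmetric space of non-compact type. The simplest joint eigenfunctions of its invariant differential operators are the plane waves, which are attached to the points of the boundary $G/P$. Helgason \cite{He} conjectured that every joint eigenfunction is a superposition of plane waves with a hyperfunction as coefficient. This was proved by Kashiwara, Kowata, Minemura, Okamoto, Oshima and Tanaka \cite{K6}, by taking boundary values in a realization where the operators have regular singularities. Oshima and Sekiguchi \cite{OS} carried the method over to a class of pseudo-Riemannian symmetric spaces, for generic eigenvalues, and Oshima \cite{Os} announced an extension to all semisimple symmetric spaces. Their compactifications have a common generalization in the real loci of wonderful varieties. Cupit-Foutou, Parthasarathy and Ramacher \cite{CPR} defined a regularized character for the regular representation on such a locus. They asked for a closer description of this representation, and for the relation of its character to Harish-Chandra's invariant eigendistributions.

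Let now $\bX=\bG/\bH$ be a quasi-affine spherical homogeneous space of rank $r$. The open orbit of any wonderful variety is of this kind, at least after passing to the cone over it. By a theorem of Knop, the invariant differential operators on $\bX$ form a polynomial ring $\DD$. There is a parabolic subgroup $\bP$, and a lattice $\Lambda$ of $\bP$-semi-invariant rational functions $f_\mu$, whose complex powers $f^\lambda$ are eigenfunctions of $\DD$. Their translates $f^\lambda(g^{-1}x)$ are the plane waves. Given a real form $X$ of $\bX$, we study the spaces
\[
\E^i_\lambda(U)=\Ext^i_{\DD}\big(\C_\lambda,\B(U)\big),\qquad U\subset X\text{ open},
\]
where $\B$ denotes hyperfunctions and $\C_\lambda$ is the eigenvalue of $f^\lambda$. Thus $\E_\lambda=\E^0_\lambda$ is the joint eigenspace, and $\E^1_\lambda$ is the obstruction to solving the inhomogeneous equations.

Our first result is Helgason's conjecture for $X$ (Theorem \ref{thm:poisson}). To describe it, suppose that the real group $G$ is split, and call $\lambda$ non-resonant if $\pa{\lambda,\alpha^\vee}\notin\Z$ for all roots $\alpha$ of the unipotent radical of $\bP$. For such $\lambda$ we show that the Poisson transform
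\[
(\phi_\varepsilon)\longmapsto\sum_{\varepsilon\in\Lambda/2\Lambda}\int_{G/P}\phi_\varepsilon(g)\,\big(|f|^\lambda\sgn f_\varepsilon\big)(g^{-1}x)
\]
is a bijection from the hyperfunction vectors of $2^r$ principal series representations onto $\E_\lambda(X)$, and that distributions correspond to tempered eigenfunctions. In this explicit form we assume $\lambda$ to be admissible, which ensures that the kernels have no pole. All $\lambda$ with real part in the weight cone of $\C[\bX]$ are admissible, and so are all $\lambda$ outside a locally finite union of hyperplanes. With the kernels defined intrinsically, the theorem holds without admissibility and for every real form.

At resonant eigenvalues the real flag manifold no longer suffices. Our second result says that the complex one does (Theorem \ref{thm:waves}). The plane waves form a sheaf $\W_\lambda$ on the open $\bG$-orbit $\bZ$ of $\bX\times\bG/\bP$. For every admissible $\lambda$, every real form and every open $U\subset X$ we prove
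\[
\E^i_\lambda(U)\simeq H^{d+i}\big(\bZ\cap(U\times\bG/\bP),\W_\lambda\big),\qquad d=\dim\bG/\bP .
\]
If $\bG$ is semisimple and $\bH$ is a connected symmetric subgroup, this formula covers every eigenvalue, those of the discrete series included.

Finally, the $K$-finite parts of the $\E^i_\lambda(X)$ are Harish-Chandra modules, so the alternating sum $\Theta_\lambda$ of their characters is an invariant eigendistribution on all of $G$. For split $X$ and \emph{every} $\lambda$ we prove that $\Theta_\lambda$ is the character of the principal series above. It is therefore given by a sum over fixed points (Theorem \ref{thm:char}).

The proofs rest on an algebraic statement (Proposition \ref{prop:kostant}): the eigenvalue system is the direct image, along $\bG/\bP$, of the Bernstein module of the plane waves. This is an analogue for spherical subgroups of Kostant's theorem on the cyclicity of spherical vectors \cite{Ko}, and we derive it from Knop's results on the cotangent bundle. No boundary values or Cartan decompositions are used. The idea of moving a solution complex to the complex flag variety is due to Kashiwara and Schmid \cite{KS}; see \cite{DS} for the general formalism, and \cite{Gin} for the use of complex horospheres. Beyond symmetric spaces, the closest earlier results known to us are those of Kuit and Sayag \cite{KuS}, who determined the invariant functionals on generic principal series, and the holonomicity theorems of \cite{AGM,Li}.

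Two limitations should be mentioned. For $G/K$, the Poisson transform is also bijective at certain resonant parameters \cite{K6}, and Theorem \ref{thm:poisson} does not recover this. For non-symmetric $\bX$, we give no explicit description of $\E_\lambda(X)$ when $\lambda$ is both resonant and inadmissible.

\section{Spherical varieties}

Complex groups and varieties are written in boldface, their real points in ordinary type, and complex Lie algebras in gothic type. Let $\bG$ be connected and reductive, with Borel subgroup $\bB$ and maximal torus $\bT\subset\bB$. We write $\Sigma(\cdot)$ for the set of roots of a subgroup and $\rho$ for the half sum of $\Sigma(\bB)$. An element $\xi\in\g$ acts on functions by $\xi\phi(x)=\frac d{ds}\phi(e^{-s\xi}x)|_{s=0}$.

Let $\bX=\bG/\bH$ be \emph{spherical} of dimension $n$, so that $\bB$ has an open orbit $\oX$ and hence finitely many orbits. We assume throughout that $\bX$ is quasi-affine. For an arbitrary spherical orbit in a projective space, the punctured cone over it is quasi-affine and spherical under $\bG\times\C^*$. Passing to this cone amounts to treating all powers of an ample line bundle at once.

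Let $\bP=\bP^u\bL$, with $\bT\subset\bL$, be the stabilizer of $\oX$. Put $\bY=\bG/\bP$ and $d=\dim\bY$, and let $\rho_P$ be the half sum of $\Sigma(\bP^u)$. The weights of the $\bB$-semi-invariant rational functions form a lattice $\Lambda$, of rank $r$ say. Let $f_\mu$ be the function of weight $\mu$ with value $1$ at a fixed point $x_0\in\oX$. The $\mu$ for which $f_\mu$ is regular form a monoid $\Lambda^+$ of dominant weights. It generates $\Lambda$ and spans a polyhedral cone $C$. By the local structure theorem \cite{BLV},
\[
f_\mu(p^{-1}x)=\mu(p)f_\mu(x),\qquad p\in\bP,
\]
and the $f_\mu$ make $\oX$ a principal $\bP^u$-bundle over $\Hom(\Lambda,\C^*)$. In particular, $n=d+r$.

For $\lambda=\sum s_i\mu_i\in\af^*:=\Lambda\otimes\C$, let $f^\lambda=\prod f_{\mu_i}^{s_i}$, a multivalued function on $\oX$. The set
\[
\bZ=\{(x,g\bP): g^{-1}x\in\oX\}
\]
is the open $\bG$-orbit in $\bX\times\bY$. We denote its inclusion by $j$, and the projections of $\bX\times\bY$ to $\bX$ and $\bY$ by $p$ and $q$. The logarithmic differential
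\[
\omega_\lambda:\bZ\to T^*\bX,\qquad \omega_\lambda(x,g\bP)=d_x\log f^\lambda(g^{-1}x),
\]
is a regular map which depends linearly on $\lambda$.

\begin{theorem}[Knop \cite{Kn1,Kn2,Kn3}]\label{thm:knop}
\leavevmode
\begin{enumerate}
\item The algebra $\DD$ of invariant differential operators on $\bX$ is a polynomial ring in generators $D_1,\dots,D_r$ whose principal symbols $\psi_1,\dots,\psi_r$ freely generate $\C[T^*\bX]^{\bG}$.
\item The map $\Psi=(\psi_1,\dots,\psi_r):T^*\bX\to\C^r$ is flat, and its generic fibres are irreducible.
\item The map $\bZ\times\af^*\to T^*\bX$, $(z,\lambda)\mapsto\omega_\lambda(z)$, is dominant.\qed
\end{enumerate}
\end{theorem}

For $D\in\DD$ the quotient $\chi_\lambda(D)=Df^\lambda/f^\lambda$ is $\bB$-invariant, hence constant. This defines the $\DD$-module $\C_\lambda$. If $D_i$ has order $e_i$, then
\[
\chi_{\lambda+t\nu}(D_i)=c_i(\nu)t^{e_i}+O(t^{e_i-1}),
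\]
where $c(\nu)\in\C^r$ is the constant value of $\Psi\circ\omega_\nu$.

\begin{lemma}\label{lem:nu}
There are $\mu_1,\dots,\mu_k\in\Lambda^+$ spanning $C$ whose sum $\nu$ has the following properties.
\begin{enumerate}
\item[(a)] $\oX=\{f_\nu\ne0\}$, and $\pa{\nu,\alpha^\vee}>0$ for $\alpha\in\Sigma(\bP^u)$.
\item[(b)] The fibre $\Psi^{-1}(c(\nu))$ is reduced, and $\omega_\nu(\bZ)$ is dense in it.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal of $\bX\setminus\oX$ in $\C[\bX]$ is non-zero and $\bB$-stable, so it contains some $f_{\mu_1}$. Choose $\mu_2,\dots,\mu_{k-1}$ spanning $C$. For $\nu$ in the Zariski dense set $\mu_1+\dots+\mu_{k-1}+\Lambda^+$ we have $\oX=\{f_\nu\neq0\}$. The stabilizer of $\C f_\nu$ is then $\bP$, which gives (a). The map in Theorem \ref{thm:knop}(3) is generically finite, since both sides have dimension $2n$, and $c$ is dominant. For generic $\nu$, the fibre in (b) is therefore reduced and irreducible of dimension $2n-r=\dim\bZ$, and $\omega_\nu$ is generically finite.
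\end{proof}

We fix such a $\nu$. Let $b_\lambda(t)$ be the monic polynomial of least degree such that, locally on $\bX$,
\begin{equation}\label{eq:b}
b_\lambda(t)f^{\lambda+t\nu}\in\D_{\bX}[t]\,f^{\lambda+(t+1)\nu}.
\end{equation}

\begin{definition}
We call $\lambda\in\af^*$ \emph{dominant} if $\pa{\lambda+\rho,\alpha^\vee}\notin\{0,-1,-2,\dots\}$ for all $\alpha\in\Sigma(\bB)$. We call it \emph{admissible} if, in addition, $b_\lambda(l)\ne0$ for all integers $l\ge0$.
\end{definition}

By Sabbah \cite{Sa} and Gyoja \cite{Gy}, there is a relation $b(s)\prod f_{\mu_i}^{s_i}\in\D_{\bX}[s]\prod f_{\mu_i}^{s_i+1}$ in which $b$ is a product of factors $a_1s_1+\dots+a_ks_k+a$ with rational $a_i\geq0$ and $a>0$. For $\lambda=\sum s_i\mu_i$, the polynomial $b_\lambda(t)$ divides $b(s_1+t,\dots,s_k+t)\neq0$. Hence $\lambda$ is admissible whenever $\re\lambda\in C$. Choosing $s$ linearly in $\lambda$, we also see that the inadmissible $\lambda$ lie in a locally finite union of hyperplanes.

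Next, let $\sigma$ denote compatible real structures on $\bG$ and $\bX$, with real loci $G$ and $X\neq\emptyset$. We take $x_0$ real and $\bT$ maximally split over $\R$. We choose $\bB$ inside the complexification of a minimal parabolic subgroup $P_{\min}$ of $G$. For each positive root $\alpha$, either $\sigma\alpha>0$ or $\sigma\alpha=-\alpha$. Let $\bQ$ be the parabolic subgroup generated by $\bP$ and $\sigma(\bP)$. The real locus of $\bG/\bQ$ is $G/Q$.

\begin{lemma}\label{lem:Q}
We have $\Sigma(\bQ)=\{\alpha:\pa{\nu+\sigma\nu,\alpha^\vee}\ge0\}$. Moreover, $\mathfrak q=\mathfrak m\oplus\mathfrak s$, where $\mathfrak s\subset\mathfrak p$ is an ideal of $\mathfrak q$, and $\mathfrak m$ is the complexified Lie algebra of a compact connected semisimple subgroup $M\subset Q$.
\end{lemma}

\begin{proof}
Average $|f_\nu|^2$ over the compact Langlands factor of $P_{\min}$. The result is the restriction to $X$ of a non-zero regular function which is $P_{\min}$-semi-invariant of weight $\nu+\sigma\nu$. Thus $\nu+\sigma\nu\in\Lambda^+$, and the $\sigma$-stable parabolic subgroup defined by this weight contains $\bP$, hence $\bQ$.

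Let $\alpha>0$ be orthogonal to $\nu+\sigma\nu$. If $\sigma\alpha>0$, then $\pa{\nu,\alpha^\vee}=0$, so $\alpha\in\Sigma(\bL)$. Otherwise $-\alpha=\sigma\alpha$. In both cases $-\alpha\in\Sigma(\bQ)$, which proves the first claim. The root spaces of the first kind and their opposites generate the non-compact simple factors of the Levi subalgebra of $\mathfrak q$. Let $\mathfrak s$ be the sum of these factors, the centre of the Levi subalgebra and $\mathfrak q^u$, and let $\mathfrak m$ be the sum of the compact simple factors.
\end{proof}

\begin{definition}
If $G$ is split, let $\Xi=\{\alpha^\vee:\alpha\in\Sigma(\bP^u)\}$. Otherwise, let
\[
\Xi=\{\alpha^\vee+\beta^\vee:\alpha\in\Sigma(\bQ^u),\ \beta\in\Sigma(\bQ)\}.
\]
We call $\lambda$ \emph{non-resonant} if it is dominant and $\pa{\lambda,\eta}\notin\Z$ for all $\eta\in\Xi$.
\end{definition}

For split $G$, dominance follows from the second condition. In all cases $\pa{\nu+\sigma\nu,\eta}>0$ for $\eta\in\Xi$, so the second condition excludes only a discrete subset of each line $\lambda+\C(\nu+\sigma\nu)$. The role of $\Xi$ is explained by the next lemma.

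\begin{lemma}\label{lem:circle}
Suppose that the image of $y\in\bY$ in $\bG/\bQ$ is not real. Then there are $g\in\bG$ and $\eta\in\Xi$ such that $y=g\bP$ and $g\eta(z)g^{-1}\in G$ for $|z|=1$.
\end{lemma}

\begin{proof}
Every Borel subgroup contains a $\sigma$-stable maximal torus, so we can write $y=g\bP$ with $g\bT g^{-1}$ stable under $\sigma$. Let $\sigma'$ be the induced involution on the roots and cocharacters of $\bT$. We need $\eta\in\Xi$ with $\sigma'\eta=-\eta$. As $g\bQ g^{-1}$ is not $\sigma$-stable, some $\alpha\in\Sigma(\bQ^u)$ satisfies $\sigma'\alpha\notin\Sigma(\bQ^u)$. Then $\beta=-\sigma'\alpha$ lies in $\Sigma(\bQ)$, and we take $\eta=\alpha^\vee+\beta^\vee$.

If $G$ is split, $\sigma'$ is an involution in the Weyl group of $\bG$ which does not belong to that of $\bL$. It is a product of reflections in mutually orthogonal positive roots. One of these lies in $\Sigma(\bP^u)$, and we take its coroot instead.
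\end{proof}

We say that $X$ is \emph{split} if $\sigma$ fixes $\Lambda$ pointwise. This holds if $G$ is split, and also for Riemannian symmetric spaces of non-compact type. In that case $\bQ=\bP$, the $f_\mu$ are real, and $\mathring X=X\cap\oX$ is diffeomorphic to $\R^d\times(\R^*)^r$.

\section{Microlocal analysis of the eigenvalue equations}

All $\D$-modules are algebraic, while solutions and sheaf cohomology of solutions are taken in the classical topology. Write $\D=\D_{\bX}$ and $\Sol=\RsHom_\D(\cdot,\Oc^{an})$. If $o$ is the orientation sheaf of $X$, extended by zero, then $\B_X=\RsHom(o,\Oc^{an})[n]$. Put
\[
\M_\lambda=\D\Big/\sum\D\big(D_i-\chi_\lambda(D_i)\big).
\]
Since $\Psi$ is flat, the Koszul complex of the $D_i-\chi_\lambda(D_i)$ is a free resolution of $\M_\lambda$. Since $\B_X$ is flabby, it follows that
\begin{equation}\label{eq:E}
\E^i_\lambda(U)=H^i\big(U,\RsHom_\D(\M_\lambda,\B_X)\big).
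\end{equation}

We recall two facts about a holonomic $\D$-module $\Hc$; see \cite[Chapter 4]{HTT} and \cite[Section 3.4]{KSc}. First, its de Rham complex $F(\Hc)=\RsHom_\D(\Oc,\Hc^{an})$ is algebraically constructible. Second, for any complex manifold $\Delta$ one has the K\"unneth formula
\begin{equation}\label{eq:kun}
\RsHom_\D(\Hc,\Oc^{an}_{\bX\times\Delta})\simeq\Sol(\Hc)\boxtimes\Oc^{an}_\Delta\simeq\RsHom\big(p^{-1}F(\Hc),q^{-1}\Oc^{an}_\Delta\big).
\end{equation}
By Verdier duality, $\RHom_\D(\Hc,\B_X)\simeq R\Gamma_c(X,o\otimes F(\Hc))^*[-n]$, which has finite-dimensional cohomology. In the same way, for a real analytic manifold $S$ the external product is an isomorphism
\begin{equation}\label{eq:kunB}
\RHom_\D(\Hc,\B_X)\otimes\B(S)\simeq\RHom_\D(\Hc,\B_{X\times S}).
\end{equation}

\subsection{The toric case}
The two local phenomena behind our results can be seen for $\C^*$ acting on $\C$. The module $\D_\C[t]z^{\lambda+t}$, taken modulo $t$, is given by the single equation $(z\partial_z-\lambda)v=0$. If $\lambda\neq-1,-2,\dots$, every solution on $\R^*$ extends uniquely to a hyperfunction solution on $\R$. This includes $\lambda=0,1,2,\dots$, where $z^\lambda$ itself satisfies more equations, and that is the reason for introducing $t$. On the unit circle, on the other hand, $z\partial_z-\lambda$ is invertible unless $\lambda\in\Z$. The first fact will let us compute on $\bZ$. The second, combined with Lemma \ref{lem:circle}, will remove the non-real points of the flag variety.

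\subsection{The parabolic case}
We now consider the plane wave attached to the single parabolic subgroup $\bP$. Fix $\lambda\in\af^*$ and set
\[
\N_0^l=\D[t]f^{\lambda+(t+l)\nu}\subset\Oc[f_\nu^{-1},t]f^{\lambda+t\nu},\qquad\N_0=\N_0^0,\qquad\K_0=\N_0/t\N_0 .
\]

\begin{lemma}\label{lem:K0}
\leavevmode
\begin{enumerate}
\item[(a)] The modules $\N_0^l/t^m\N_0^l$ are regular holonomic.
\item[(b)] If $b_\lambda$ has no integer zero $\ge l$, the stalks of $F(\N_0^l/t^m\N_0^l)$ vanish outside $\oX$.
\item[(c)] Let $\eta$ be a cocharacter of $\bT$, and suppose that $g\eta(z)g^{-1}\in G$ for $|z|=1$. Then $e^{2\pi i\pa{\lambda+t\nu,\eta}}-1$ annihilates $H^\bullet_c\big(X,o\otimes g_*F(\N_0/t^m\N_0)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $l$, the module $\N_0^l/t\N_0^l$ is the $!$-extension of the regular connection $\Oc_{\oX}f^\lambda$ \cite[Section 4.2]{BB2}, \cite[Section 3.8]{Gi}. It is thus regular holonomic, and its de Rham complex is an extension by zero. By \eqref{eq:b}, $b_\lambda(t+l)$ annihilates $\N_0^l/\N_0^{l+1}$. After localization at $t=0$, any two of the $\N_0^l$ therefore contain each other up to a power of $t$, and those in (b) coincide. Since there is no $t$-torsion, (a) and (b) follow by filtering with powers of $t$.

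For (c), write $F=g_*F(\N_0/t^m\N_0)$ and $a(z,x)=g\eta(z)^{-1}g^{-1}x$. Pulling back by $a$ multiplies $f^{\lambda+t\nu}(g^{-1}x)$ by $z^{\pa{\lambda+t\nu,\eta}}$. So $a^{-1}F$ is the external product, over $\C[t]/t^m$, of $F$ with a local system of monodromy $e^{\pm2\pi i\pa{\lambda+t\nu,\eta}}$. Restrict to $S^1\times X$, tensor with $o$, and take the direct image with proper supports to $S^1$. We obtain local systems with fibres $H^i_c(X,o\otimes F)$ and with this monodromy. They are constant, because $(z,x)\mapsto(z,a(z,x))$ is an automorphism of $S^1\times X$ over $S^1$.
\end{proof}

\subsection{The general case}
We now let the parabolic subgroup vary. By a \emph{relative module} on the product of $\bX$ with a flag variety $\bY'$ we mean a coherent module over $\D\boxtimes\Oc_{\bY'}$. Let $u$ stand for $f^{\lambda+t\nu}(g^{-1}x)$. Formally, $u$ is a generator of the trivial line bundle on $\bZ$ with $d_xu=\omega_{\lambda+t\nu}u$. Put
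\[
\N=(\D\boxtimes\Oc_{\bY})[t]\,u\subset j_*\Oc_{\bZ}[t]u,\qquad\K=\N/t\N .
\]
Let $y\mapsto g_y$ be a section of $\bG\to\bY$ over a Zariski open set $\Delta$, and set $\kappa(x,y)=g_y^{-1}x$. In the coordinates $(\kappa,y)$ on $\bX\times\Delta$ we have
\begin{equation}\label{eq:triv}
\N\simeq\N_0\boxtimes\Oc_\Delta,\qquad\K\simeq\K_0\boxtimes\Oc_\Delta .
\end{equation}

Let $\D_\lambda$ be the sheaf of twisted differential operators on $\bG/\bB$ which acts on local functions with $\phi(gb)=b^\lambda\phi(g)$. We use the theorem of Beilinson and Bernstein \cite{BB1} in the following form. The map $\mathfrak U(\g)\to\Gamma(\D_\lambda)$ is onto. For dominant $\lambda$, every quasi-coherent $\D_\lambda$-module $\F$ has no higher cohomology and equals $\D_\lambda\otimes_{\mathfrak U(\g)}\Gamma(\F)$.

\begin{lemma}\label{lem:BB}
Let $\lambda$ be dominant, $\bP'\supset\bP$ parabolic, and $\varphi:\bX\times\bY\to\bX\times\bG/\bP'$ the projection. Then $R^i\varphi_*\K=0$ for $i>0$, and the relative module $\varphi_*\K$ is generated by $u$.
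\end{lemma}

\begin{proof}
Local sections of $\bG\to\bG/\bP'$ trivialize the situation, so it suffices to consider $\bX'\times\bP'/\bP$ with $\bX'\subset\bX$ open and affine. The Levi subalgebra $\mathfrak l'$ of $\mathfrak p'$ acts there by differentiation in $g$. This action commutes with $\D$. Since $u$ depends only on $g^{-1}x$,
\begin{equation}\label{eq:xy}
\xi_g\,u=-\xi_x\,u .
\end{equation}
The action therefore preserves $\N$. It makes the pull-back of $\K$ to $\bP'/\bB$ a quasi-coherent $\D_\lambda$-module for the Levi subgroup. This module is a quotient of $\D(\bX')\otimes\D_\lambda$, and pulling back does not change its cohomology. By the Beilinson--Bernstein theorem the higher cohomology vanishes, and the global sections are $\D(\bX')\,\mathfrak U(\mathfrak l')u$. By \eqref{eq:xy}, this equals $\D(\bX')u$.
\end{proof}

Now set $\widetilde\M=\D[t]/\sum\D[t](D_i-\chi_{\lambda+t\nu}(D_i))$, so that $\widetilde\M/t\widetilde\M=\M_\lambda$. Define $\iota:\widetilde\M\to p_*\N$ by $1\mapsto u$. The next proposition is the key step. It says that the plane waves, taken together, satisfy no equations besides the eigenvalue equations.

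\begin{proposition}\label{prop:kostant}
\leavevmode
\begin{enumerate}
\item[(a)] For every $\lambda$, the map $\iota$ is injective.
\item[(b)] If $\lambda$ is dominant, $\iota$ induces an isomorphism $\M_\lambda\simeq Rp_*\K$. Furthermore, $\K_0$ is the quotient of $\M_\lambda$ by the relations $\xi-\lambda(\xi)$, $\xi\in\mathfrak b$.
\item[(c)] For every $\lambda$, some non-zero polynomial in $t$ annihilates the cokernel of $\iota$ and the $R^ip_*\N$, $i>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work over an affine open subset $\bX'$ of $\bX$.

(a) Filter $\D[t]$ by order, giving $t$ degree one. The associated graded ring is $A=\C[T^*\bX'][t]$. The symbols of the relations of $\widetilde\M$ generate the homogeneous ideal $I=(\psi_i-c_i(\nu)t^{e_i})_i$. The ring $A/I$ is flat over $\C[t]$, since it arises from $\Psi$ by base change. It therefore embeds in $(A/I)[t^{-1}]$. By rescaling covectors, the latter is the ring of Laurent polynomials over the coordinate ring of $\Psi^{-1}(c(\nu))$.

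Suppose that $Ru=0$, where $R\in\D[t]$ has degree $e$ and symbol $s$. The coefficient of $t^e$ in $Ru/u$ is $s(\omega_\nu,1)$, so this function vanishes on $\bZ$. By Lemma \ref{lem:nu}(b), $s$ is zero in $(A/I)[t^{-1}]$, and hence $s\in I$. Subtracting a combination of the relations lowers the degree of $R$. By induction, $R$ is zero in $\widetilde\M$.

(b) Since $p$ is projective, the $R^ip_*\N$ are coherent over $\D[t]$. In particular, the cokernel $\mathcal C$ of $\iota$ is Noetherian. Consider
\[
\M_\lambda\longrightarrow p_*\N/t\,p_*\N\hookrightarrow p_*\K .
\]
The composite is onto by Lemma \ref{lem:BB} for $\bP'=\bG$. So the second map is bijective and $t\,\mathcal C=\mathcal C$. A surjective endomorphism of a Noetherian module is injective. Thus $\mathcal C$ has no $t$-torsion, and by (a) the first map is injective as well. The higher direct images of $\K$ vanish by Lemma \ref{lem:BB}.

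By the Beilinson--Bernstein theorem, the fibre $\K_0$ of $\K$ at the base point of $\bY$ is the quotient of $p_*\K$ by the images of the operators $\xi_g+\lambda(\xi)$, $\xi\in\mathfrak b$. In view of \eqref{eq:xy}, this is the second assertion.

(c) For all large real $a$, the weight $\lambda+a\nu$ is dominant. The proof of (b) then shows that $t-a$ is surjective on $\mathcal C$. It is also surjective on $R^ip_*\N$ for $i>0$, by Lemma \ref{lem:BB}. By generic freeness, applied to associated graded modules, these coherent $\D[t]$-modules become free over $\C[t,h^{-1}]$ for some $h\neq0$. Taking $a$ with $h(a)\ne0$, we see that they become zero. So a power of $h$ annihilates them.
\end{proof}

We now pass to solutions. For a flag variety $\bY'$, let $\Omega$ be the sheaf on $\bX\times\bY'$ of holomorphic forms of top degree along $\bY'$. For a relative module $\F$ put
\[
\Sc(\F)=\RsHom_{\D\boxtimes\Oc_{\bY'}}(\F,\Omega)[\dim\bY'] .
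\]
If $\bY'$ is a point, this is $\Sol(\F)$.

\begin{lemma}\label{lem:dual}
Let $\varphi:\bX\times\bY'\to\bX\times\bY''$ be induced by a projection of flag varieties. Integration along the fibres gives an isomorphism $R\varphi_*\Sc(\F)\simeq\Sc(R\varphi_*\F)$.
\end{lemma}

\begin{proof}
The trace map $R\varphi_*\Omega[\dim\bY']\to\Omega[\dim\bY'']$ is $\D\boxtimes\Oc_{\bY''}$-linear, and so it defines the morphism. If $\F=\D\boxtimes\mathcal L$ for a line bundle $\mathcal L$, the claim is relative Serre duality combined with GAGA. Locally on the target, any $\F$ is a quotient of a finite sum of such modules, with kernel $\F'$ say. The cone of the morphism for $\F$ is then the cone for $\F'$, moved up by one degree. These cones are bounded below uniformly in $\F$, so iteration shows that they vanish.
\end{proof}

Combining \eqref{eq:kun} with \eqref{eq:triv}, we obtain on $\bX\times\Delta$
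\begin{equation}\label{eq:Sloc}
\Sc(\N/t^m\N)\simeq\RsHom\big(\kappa^{-1}F(\N_0/t^m\N_0),\,q^{-1}\Omega_\Delta\big)[d].
\end{equation}

\begin{definition}
The \emph{sheaf of plane waves} $\W_\lambda$ on $\bZ$ consists of the sections $w$ of $\Omega$ with $d_xw=\omega_\lambda w$. Locally, these are the forms $\phi(y)f^\lambda(g_y^{-1}x)\,dy$ with $\phi$ holomorphic.
\end{definition}

We can now prove the main result of this section.

\begin{theorem}\label{thm:waves}
Assume one of the following:
\begin{enumerate}
\item $\lambda$ is admissible, for instance $\re\lambda\in C$;
\item $\bG$ is semisimple, $\bH$ is a connected symmetric subgroup, and $\re\pa{\lambda+\rho_P,\alpha^\vee}\ge0$ for all $\alpha\in\Sigma(\bP^u)$.
\end{enumerate}
Then
\begin{equation}\label{eq:sol}
\Sol(\M_\lambda)\simeq R(p\circ j)_*\W_\lambda[d].
\end{equation}
For every real form, every open $U\subset X$ and every $i\in\Z$, there are isomorphisms
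\[
\E^i_\lambda(U)\simeq H^{d+i}\big(\bZ\cap(U\times\bY),\W_\lambda\big),
\]
compatible with restriction and with translation by $G$. For $\bG$ and $\bH$ as in \emph{(2)}, every character of $\DD$ is of the form $\chi_\lambda$ with $\lambda$ as in \emph{(2)}.
\end{theorem}

\begin{proof}
In case (1), $F(\K_0)$ is an extension by zero from $\oX$, by Lemma \ref{lem:K0}(b). So \eqref{eq:Sloc} shows that
\[
\Sc(\K)=Rj_*j^{-1}\Sc(\K)=Rj_*\W_\lambda[d].
\]
Now \eqref{eq:sol} follows from Proposition \ref{prop:kostant}(b) and Lemma \ref{lem:dual}.

In case (2), consider the real form of $\bG$ whose maximal compact subgroup has the same complexified Lie algebra as $\bH$. Then $\bP$ is conjugate to the complexification of its minimal parabolic subgroup, and $\lambda+\rho_P$ is the usual Harish-Chandra parameter of $\chi_\lambda$. This gives the last assertion of the theorem. It also gives $\chi_\lambda(D^t)=\chi_{\lambda'}(D)$, where $\lambda'=-\lambda-2\rho_P$ and $D^t$ is the transpose with respect to an invariant volume form.

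Let $u'$ be defined like $u$, with $\lambda'$ in place of $\lambda$. Put $\mathcal J=j_*\Oc_{\bZ}[t]u'$ and $\bar{\mathcal J}=\mathcal J/t\mathcal J$. The map $p\circ j$ is affine, so $Rp_*\bar{\mathcal J}=p_*\bar{\mathcal J}$. The fibre of this equivariant sheaf at $e\bH$ is the Harish-Chandra module of the spherical principal series with parameter $\lambda+\rho_P$. Kostant's theorem \cite{Ko} states that its spherical vector is cyclic when the real part of the parameter lies in the closed positive chamber. The map $\iota$ for $\lambda'$, viewed as a map into $p_*\mathcal J$, is therefore onto modulo $t$. It is injective by Proposition \ref{prop:kostant}(a). The $\bH$-isotypic components of the fibre of its cokernel are finitely generated over $\C[t]$. The Noetherian argument used above thus yields $\M_{\lambda'}\simeq Rp_*\bar{\mathcal J}$.

Take de Rham complexes along $\bX$, an operation which commutes with $Rp_*$ by GAGA. By transposition of the Koszul complex, that of $\M_{\lambda'}$ is $\Sol(\M_\lambda)[r-n]$. That of $\bar{\mathcal J}$ is $Rj_*\W'$, where $\W'$ is the sheaf of functions with $d_x\phi=-\omega_{\lambda'}\phi$. Indeed, this is \eqref{eq:kun} for the dual of $\Oc[f_\nu^{-1}]f^{\lambda'}$, which is a $!$-extension. Since $\bX$ has an invariant volume form, $2\rho_P\in\Lambda$, and $f_{-2\rho_P}(g^{-1}x)$ is a nowhere vanishing section of $\Omega$ on $\bZ$. Multiplication by it identifies $\W'$ with $\W_\lambda$. As $n-r=d$, we get \eqref{eq:sol} again.

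Finally, apply $\RsHom(o,\cdot)[n]$ to \eqref{eq:sol}. Since $\W_\lambda$ is locally pulled back from $\bY$, the complex $\RsHom(p^{-1}o,\W_\lambda)[n]$ is the restriction of $\W_\lambda$ to $\bZ\cap(X\times\bY)$. The formula for $\E^i_\lambda(U)$ now follows from \eqref{eq:E}. All morphisms used are natural, and hence equivariant.
\end{proof}

\begin{remark}
Let $X=S^2$ and $G=\mathrm{SO}(3)$, and let $\lambda$ be the weight of the harmonic polynomials of degree $l$. Then $\bZ\cap(X\times\bY)$ is a bundle of annuli over $\bY=\mathbb P^1$, and $\W_\lambda\simeq q^{-1}\Oc(-2l-2)$. The theorem gives $\E^0_\lambda(X)\simeq\E^1_\lambda(X)\simeq H^1(\mathbb P^1,\Oc(-2l-2))$, which is the Borel--Weil--Bott realization of the spherical harmonics.
\end{remark}

\section{Poisson transforms and fixed point formulae}

If a compact Lie group acts analytically on a manifold, the distributions on the group act on hyperfunctions by convolution, that is, by an external product followed by integration along compact fibres. In particular, the projections onto isotypic components are defined on hyperfunctions. For the Casimir element $\mathsf c$ of a compact semisimple group and any $a\in\C$, the operator $\mathsf c-a$ has a convolution inverse modulo finitely many of these projections. Hence an eigenfunction of $\mathsf c$ spans a finite-dimensional representation.

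\subsection{Poisson transforms}
Let $\lambda$ be dominant, and define
\[
V^0_\lambda=\{v\in\E_\lambda(X):\xi v=\lambda(\xi)v\text{ for }\xi\in\mathfrak b\},\qquad V_\lambda=\mathfrak U(\mathfrak m)V^0_\lambda .
\]
By Proposition \ref{prop:kostant}(b), $V_\lambda^0=\Hom_\D(\K_0,\B_X)$, so this space is finite-dimensional. Its elements are tempered distributions, as are all hyperfunction solutions of an algebraic regular holonomic system. The latter is \cite[Section 8]{Ka}, applied to a smooth real compactification of $\bX$.

Let $J\subset\mathfrak U(\mathfrak q)$ be the ideal generated by the $\xi-\lambda(\xi)$, $\xi\in\mathfrak s$, and by the central elements of $\mathfrak U(\mathfrak m)$ which kill highest weight vectors of weight $\lambda$. It is $\bQ$-stable and annihilates the generator of $\K_0$.

\begin{lemma}\label{lem:V}
Let $S$ be a real analytic manifold. The hyperfunctions on $X\times S$ annihilated by $J$ and by the $D_i-\chi_\lambda(D_i)$ form the space $V_\lambda\otimes\B(S)$. In particular, $V_\lambda$ is a finite-dimensional representation of $Q$.
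\end{lemma}

\begin{proof}
Such a hyperfunction is an eigenfunction of the Casimir element of $M$, hence $M$-finite. By its infinitesimal character and the dominance of $\lambda$, the $M$-module which it spans is generated by highest weight vectors of weight $\lambda$. These are solutions of $\K_0$, so they lie in $V_\lambda^0\otimes\B(S)$ by \eqref{eq:kunB}. The converse is clear. The external product is injective on $V_\lambda\otimes\B(S)$, since it is injective on highest weight vectors.
\end{proof}

Let $\V_\lambda$ be the tensor product of $G\times_QV_\lambda$ with the density bundle of $G/Q$. In terms of a basis $(v_a)$ of $V_\lambda$ and a local section $g_y$ of $G\to G/Q$, a hyperfunction section $\phi$ of $\V_\lambda$ is given by densities $\phi_a$. It defines the hyperfunction
\[
w_\phi(x,y)=\sum_a\phi_a(y)\,v_a(g_y^{-1}x)
\]
on $X\times G/Q$, which is a sum of external products in the coordinates $(g_y^{-1}x,y)$.

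\begin{definition}
The \emph{Poisson transform} is the $G$-equivariant map
\[
\Pc_\lambda:\B(G/Q,\V_\lambda)\to\E_\lambda(X),\qquad\Pc_\lambda\phi=\int_{G/Q}w_\phi .
\]
\end{definition}

To study it, we attach to a relative module $\F$ on $\bX\times\bY'$ the complex
\[
\T(\F)=Rq_*\RsHom\big(p^{-1}o,\Sc(\F)\big)[n]
\]
on $\bY'$. By Lemma \ref{lem:dual}, $\T$ commutes with direct images along projections of flag varieties. In particular, $R\Gamma(\bY',\T(\F))=\RHom_\D(Rp_*\F,\B_X)$. Suppose that $\bY'$ has a non-empty real locus $Y'$. Let $\B'$ be the sheaf of hyperfunctions on $X\times Y'$ which are densities along $Y'$. Then $R\Gamma_{Y'}(\bY',\T(\F))=\RHom(\F,\B')$, and we obtain a distinguished triangle
\begin{equation}\label{eq:tri}
\RHom(\F,\B')\xrightarrow{\ \int\ }\RHom_\D(Rp_*\F,\B_X)\longrightarrow R\Gamma\big(\bY'\setminus Y',\T(\F)\big)\xrightarrow{+1}.
\end{equation}
The first arrow forgets the support and applies the trace map. By the definition of the integral of a hyperfunction, it is integration over $Y'$.

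On $\bY$, formula \eqref{eq:Sloc} and Verdier duality give
\begin{equation}\label{eq:T}
\T(\N/t^m\N)|_\Delta\simeq\RsHom(\mathcal G_m,\Omega_\Delta)[d-n],\qquad\mathcal G_m=Rq_!\big(p^{-1}o\otimes\kappa^{-1}F(\N_0/t^m\N_0)\big).
\end{equation}
Translation by an element of $\bP$ preserves $\N_0$. So for any representative $g$ of $y$, the cohomology of the stalk of $\mathcal G_m$ at $y$ is the space considered in Lemma \ref{lem:K0}(c).

\begin{theorem}\label{thm:poisson}
Let $X$ be the real locus of any real form of $\bX$, and let $\lambda$ be non-resonant.
\begin{enumerate}
\item The Poisson transform $\Pc_\lambda:\B(G/Q,\V_\lambda)\to\E_\lambda(X)$ is bijective.
\item $\Pc_\lambda\phi$ is a tempered distribution if and only if $\phi$ is a distribution.
\item If $\lambda$ is admissible, restriction identifies $V^0_\lambda$ with the space of functions on $X\cap\oX$ which are locally multiples of $f^\lambda$. If, moreover, $X$ is split, then $V_\lambda$ has the basis $|f|^\lambda\sgn f_\varepsilon$, $\varepsilon\in\Lambda/2\Lambda$, and $\E^i_\lambda(X)=0$ for $i>0$.
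\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemmas \ref{lem:circle} and \ref{lem:K0}(c), $\mathcal G_1$ vanishes at every point whose image in $\bY'=\bG/\bQ$ is not real. By \eqref{eq:T}, $\T(\K)$ vanishes on this open set. Let $\K'$ be the direct image of $\K$ on $\bX\times\bY'$. Then $\T(\K')$ is supported on $G/Q$. By Lemma \ref{lem:BB}, Proposition \ref{prop:kostant}(b) and \eqref{eq:tri}, integration is an isomorphism
\begin{equation}\label{eq:int}
\Ext^i(\K',\B')\simeq\E^i_\lambda(X).
\end{equation}
Since $\K'$ is generated by $u$, an element of $\Hom(\K',\B')$ is determined by the image $w$ of $u$. It remains to show that the possible images are exactly the $w_\phi$.

In the coordinates $(g_y^{-1}x,y)$ we have $\K'\simeq(\D/\mathcal I)\boxtimes\Oc$, where $\mathcal I$ is the annihilator of $u$ in the restriction of $\K$ to $\bX\times\bQ/\bP$. This ideal contains the $D_i-\chi_\lambda(D_i)$. It also contains $J$, by \eqref{eq:triv} and because $J$ is $\bQ$-stable. So Lemma \ref{lem:V} shows that $w=w_\phi$ for a unique $\phi$. Conversely, $\mathcal I$ annihilates the generator of $\K_0$, hence $V^0_\lambda$. Being $\bQ$-stable, it annihilates $V_\lambda$. Thus every $w_\phi$ occurs.

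(2) The tempered elements of $\E_\lambda(X)$ form the dual of a Hausdorff quotient $E$ of the space of Schwartz densities on $X$. This quotient is a smooth Fr\'echet representation of moderate growth. Since $V_\lambda$ consists of tempered distributions, pairing with its translates defines a continuous $G$-map $T:E\to C^\infty(G/Q,G\times_QV_\lambda^*)$. The transpose of $T$ is the restriction of $\Pc_\lambda$ to distributions.

Let $K\subset G$ be a maximal compact subgroup. The bijection $\Pc_\lambda$ commutes with the $K$-isotypic projections, and $K$-finite sections of $\V_\lambda$ are analytic. So the transpose of $T$, and hence $T$ itself, is bijective on each isotypic component. By the Casselman--Wallach theorem \cite{BK}, a Harish-Chandra module has only one smooth Fr\'echet globalization of moderate growth. Therefore $T$ is an isomorphism.

(3) By Lemma \ref{lem:K0}(b), $\Sol(\K_0)$ is the derived direct image of the local system $\C f^\lambda$ on $\oX$. Hence
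\[
\Ext^i_\D(\K_0,\B_X)=H^i(X\cap\oX,\C f^\lambda).
\]
If $X$ is split, then $V_\lambda=V_\lambda^0$, and $\mathring X$ has $2^r$ contractible components. This gives the basis. The vanishing follows from \eqref{eq:int}, \eqref{eq:kunB} and the flabbiness of $\B$.
\end{proof}

\begin{remark}
The basis elements in (3) are the values at $t=0$ of the analytic continuations of $|f|^{\lambda+t\nu}\sgn f_\varepsilon$. Indeed, these continuations are regular at $t=0$ by \eqref{eq:b}, and they satisfy the equations of $\N_0$. For $\re\lambda\in C$ they are locally bounded functions. Some non-resonance condition is necessary. If $\lambda\in\Lambda^+$, the kernel with $\varepsilon=\lambda$ is the regular function $f_\lambda$. The corresponding transform has finite-dimensional image, so $\Pc_\lambda$ is not injective when $d>0$.
\end{remark}

\begin{remark}
As a non-symmetric example, take $X=\mathrm{SL}(2,\R)^3/\mathrm{SL}(2,\R)$. Here $\DD$ is generated by the three Casimir operators, and the plane waves are the products of the three factors $\det(x_i^{-1}y_i,x_j^{-1}y_j)^{s_k}$, $\{i,j,k\}=\{1,2,3\}$. Suppose that $\re s_k\geq0$, and that $s_i+s_j\notin\Z$ for $i\neq j$. Then every joint eigenfunction is uniquely a sum of eight Poisson integrals over $\mathbb P^1(\R)^3$.
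\end{remark}

\subsection{Fixed point formulae}
From now on $\lambda\in\af^*$ is arbitrary. The $K$-isotypic projections commute with $\DD$, so they act on $\E^i_\lambda(X)$. Let $\E^i_{\lambda,K}$ be the sum of their images. The next proof follows the holonomicity arguments of \cite{AGM,Li}.

\begin{proposition}\label{prop:HC}
Each $\E^i_{\lambda,K}$ is an admissible $(\g,K)$-module of finite length.
\end{proposition}

\begin{proof}
Let $\tau$ be a finite-dimensional representation of $K$. Let the abelian Lie algebra $\C^r$ act on $\B(X)$ through the $D_i-\chi_\lambda(D_i)$. The cochain complex of $\C^r\oplus\mathfrak k$ with values in $\B(X)\otimes\tau^*$ has the form $\Hom_\D(\mathcal C^\bullet,\B_X)$, where $\mathcal C^\bullet$ is a finite complex of free $\D$-modules. Its cohomology contains $\Hom_K(\tau,\E^i_{\lambda,K})$ as a direct summand. It therefore suffices for admissibility to show that $\mathcal C^\bullet$ has holonomic cohomology.

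The symbol complex of $\mathcal C^\bullet$ is a Koszul complex. It is exact outside the set $\Gamma$ of covectors $\zeta\in T^*\bX$ whose image $\bar\zeta\in\g^*$ under the moment map is nilpotent and annihilates $\mathfrak k$. For $\zeta\in\Gamma$, choose a Borel subalgebra annihilated by $\bar\zeta$. Then $\bar\zeta$ is a covector on $\bG/\bB$ conormal to a $\mathbf K$-orbit, and $(\zeta,-\bar\zeta)$ is conormal to a $\bG$-orbit in $\bX\times\bG/\bB$. There are finitely many orbits of either kind. So the Liouville form vanishes on $\Gamma$, and $\dim\Gamma\le n$.

Finally, the centre of $\mathfrak U(\g)$ acts through $\DD$, hence by scalars. An admissible module with an infinitesimal character has finite length.
\end{proof}

\begin{definition}
The \emph{global character} of $X$ at $\lambda$ is
\[
\Theta_\lambda=\sum_{i=0}^r(-1)^i\,\Theta(\E^i_{\lambda,K}),
\]
where $\Theta(\cdot)$ denotes the Harish-Chandra character.
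\end{definition}

Let $X$ be split. For $g\in G$ write $\Phi_g(y)=g^{-1}y$ for $y\in Y=G/P$. At a fixed point $y=hP$ put $p_y=h^{-1}gh\in P$, and call $y$ \emph{positive} if $\mu(p_y)>0$ for all $\mu\in\Lambda$. Let $I_\lambda$ be the space of hyperfunction densities on $Y$ with values in the homogeneous bundle defined by the sum of the $2^r$ characters
\[
P\ni p\longmapsto|p|^\lambda\sgn\varepsilon(p),\qquad\varepsilon\in\Lambda/2\Lambda .
\]

\begin{theorem}\label{thm:char}
Let $X$ be split. For every $\lambda\in\af^*$, one has
\[
\sum_{i=0}^r(-1)^i[\E^i_{\lambda,K}]=[I_{\lambda,K}]
\]
in the Grothendieck group of Harish-Chandra modules. Consequently, $\Theta_\lambda$ is the locally integrable function given at regular $g\in G$ by
\[
\Theta_\lambda(g)=2^r\sum_{y\in\mathrm{Fix}(Y,g),\ y\text{ positive}}\frac{|p_y|^{\lambda+2\rho_P}}{|\det(\mathbf 1-d\Phi_g(y))|}.
\]
\end{theorem}

\begin{proof}
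We repeat the proof of Theorem \ref{thm:poisson} modulo $t^m$, and show that the errors remain bounded as $m\to\infty$. Write $\N_{[m]}=\N/t^m\N$ and $\M_{[m]}=\widetilde\M/t^m\widetilde\M$. Let $\mathring\B'$ be the restriction of $\B'$ to $\bZ\cap(X\times Y)$. Consider the morphisms
\[
\begin{aligned}
\RHom(\N_{[m]},\mathring\B')\xleftarrow{\ \mathrm{res}\ }\RHom(\N_{[m]},\B')&\xrightarrow{\ \int\ }\RHom_\D(Rp_*\N_{[m]},\B_X)\\
&\xrightarrow{\ \iota^*\ }\RHom_\D(\M_{[m]},\B_X).
\end{aligned}
\]
We claim that the cohomology of each of the three cones is annihilated by a power of $t$ which does not depend on $m$.

For $\iota^*$, this follows from Proposition \ref{prop:kostant}(c).

For $\mathrm{res}$, let $\N^l\subset\N$ correspond to $\N_0^l$ under \eqref{eq:triv}, with $l$ large. The quotient $\N/\N^l$ vanishes on $\bZ$ and is annihilated by a non-zero polynomial in $t$. With $\N^l$ in place of $\N$, restriction is an isomorphism by Lemma \ref{lem:K0}(b) and \eqref{eq:kun}.

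For $\int$, the cone is $R\Gamma(\bY\setminus Y,\T(\N_{[m]}))$ by \eqref{eq:tri}. Since $\sigma\nu=\nu$, we have $\pa{\nu,\eta}\neq0$ for all $\eta\in\Xi$. So $e^{2\pi i\pa{\lambda+t\nu,\eta}}-1$ divides $t$ in $\C[t]/t^m$. By Lemmas \ref{lem:circle} and \ref{lem:K0}(c), $t$ annihilates the cohomology sheaves of $\mathcal G_m$ outside $Y$. The complexes $\mathcal G_m$ and $\T(\N_{[m]})$ are iterated extensions of those for $m=1$, so their cohomology lies in a fixed finite range of degrees. The claim now follows from \eqref{eq:T}.

Put $E^i_m=\Ext^i_\D(\M_{[m]},\B_X)$. This is the cohomology of a Koszul complex which is an $m$-fold extension of the one computing $\E^\bullet_\lambda(X)$. By \eqref{eq:kunB}, applied to $\oX$, the complex $\RHom(\N_{[m]},\mathring\B')$ has a single cohomology group $I_m$. It lies in degree zero and is an $m$-fold extension of $I_\lambda$. Thus
\begin{equation}\label{eq:m}
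\sum(-1)^i[E^i_{m,K}]=m\sum(-1)^i[\E^i_{\lambda,K}],\qquad[I_{m,K}]=m[I_{\lambda,K}].
\end{equation}
In degree zero, the maps from $\Hom(\N_{[m]},\B')$ to $I_m$ and $E_m^0$ are restriction and integration. They commute with $\g$, $K$, $t$ and the isotypic projections. By the claim, there is an integer $a$, independent of $m$, with the following two properties. First, $t^aE^i_m=0$ for $i>0$. Second, $I_{m,K}$ and $E^0_{m,K}$ become isomorphic after removing from each a submodule and a quotient annihilated by $t^a$.

Fix an irreducible Harish-Chandra module $\pi$ and a $K$-type $\tau$ of $\pi$. Multiplication by $t$ factors as $E^i_m\to E^i_{m-1}\to E^i_m$. By the long exact sequences, the kernel of each factor is a quotient of some $\E^{i'}_\lambda(X)$. By Proposition \ref{prop:HC}, the kernel of $t$ on the $\tau$-isotypic part of $E^i_m$ therefore has dimension bounded independently of $m$. The same holds for $I_m$. So $t$ has a bounded number of Jordan blocks on these isotypic parts, and $\pi$ has bounded multiplicity in every subquotient annihilated by $t^a$. With \eqref{eq:m} we obtain
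\[
m\sum(-1)^i[\E^i_{\lambda,K}:\pi]=m\,[I_{\lambda,K}:\pi]+O(1).
\]
Letting $m\to\infty$ proves the first assertion.

By Atiyah and Bott \cite{AB}, the character of $G$ on the sections of a homogeneous vector bundle $E$ over $G/P$ is $\sum_y\mathrm{Tr}(g|E_y)/|\det(\mathbf 1-d\Phi_g(y))|$, summed over the fixed points. For $I_\lambda$ the trace on the fibre is $|p_y|^{\lambda+2\rho_P}\sum_\varepsilon\sgn\varepsilon(p_y)$. The last sum is $2^r$ if $y$ is positive, and zero otherwise.
\end{proof}

If $\bX$ is the open orbit of a wonderful variety, $\Lambda$ is generated by the spherical roots, and a fixed point $y$ is positive exactly when all spherical roots are positive at $p_y$. Like the regularized trace of \cite{CPR}, the distribution $\Theta_\lambda$ is then expressed through the spherical roots. Because it is attached to a single eigenvalue, it needs no regularization, and it is an invariant eigendistribution on the whole of $G$.

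\begin{thebibliography}{99}

\bibitem{AGM} A. Aizenbud, D. Gourevitch, and A. Minchenko, \emph{Holonomicity of relative characters and applications to multiplicity bounds for spherical pairs}, Selecta Math. \textbf{22} (2016).

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes. II}, Ann. of Math. \textbf{88} (1968).

\bibitem{BB1} A. Beilinson and J. Bernstein, \emph{Localisation de $\g$-modules}, C. R. Acad. Sci. Paris \textbf{292} (1981).

\bibitem{BB2} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem{BK} J. Bernstein and B. Kr\"otz, \emph{Smooth Fr\'echet globalizations of Harish-Chandra modules}, Israel J. Math. \textbf{199} (2014).

\bibitem{BLV} M. Brion, D. Luna, and Th. Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. \textbf{84} (1986).

\bibitem{CPR} S. Cupit-Foutou, A. Parthasarathy, and P. Ramacher, \emph{Microlocal analysis on wonderful varieties. Regularized traces and global characters}, arXiv preprint, 2014.

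\bibitem{DS} A. D'Agnolo and P. Schapira, \emph{Radon--Penrose transform for $\D$-modules}, J. Funct. Anal. \textbf{139} (1996).

\bibitem{Gin} S. Gindikin, \emph{Harmonic analysis on symmetric Stein manifolds from the point of view of complex analysis}, Jpn. J. Math. \textbf{1} (2006).

\bibitem{Gi} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. \textbf{84} (1986).

\bibitem{Gy} A. Gyoja, \emph{Bernstein--Sato's polynomial for several analytic functions}, J. Math. Kyoto Univ. \textbf{33} (1993).

\bibitem{He} S. Helgason, \emph{A duality for symmetric spaces with applications to group representations}, Adv. Math. \textbf{5} (1970).

\bibitem{HTT} R. Hotta, K. Takeuchi, and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

\bibitem{Ka} M. Kashiwara, \emph{The Riemann--Hilbert problem for holonomic systems}, Publ. Res. Inst. Math. Sci. \textbf{20} (1984).

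\bibitem{K6} M. Kashiwara, A. Kowata, K. Minemura, K. Okamoto, T. Oshima, and M. Tanaka, \emph{Eigenfunctions of invariant differential operators on a symmetric space}, Ann. of Math. \textbf{107} (1978).

\bibitem{KSc} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{KS} M. Kashiwara and W. Schmid, \emph{Quasi-equivariant $\D$-modules, equivariant derived category, and representations of reductive Lie groups}, in: Lie theory and geometry, Birkh\"auser, 1994.

\bibitem{Kn1} F. Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. \textbf{99} (1990).

\bibitem{Kn2} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. \textbf{116} (1994).

\bibitem{Kn3} F. Knop, \emph{A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. \textbf{140} (1994).

\bibitem{Ko} B. Kostant, \emph{On the existence and irreducibility of certain series of representations}, in: Lie groups and their representations (Budapest, 1971), Halsted, 1975.

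\bibitem{KuS} J. J. Kuit and E. Sayag, \emph{The most continuous part of the Plancherel decomposition for a real spherical space}, arXiv:2202.02119.

\bibitem{Li} W.-W. Li, \emph{On the regularity of $D$-modules generated by relative characters}, arXiv:1905.08135.

\bibitem{Os} T. Oshima, \emph{Poisson transformations on affine symmetric spaces}, Proc. Japan Acad. Ser. A \textbf{55} (1979).

\bibitem{OS} T. Oshima and J. Sekiguchi, \emph{Eigenspaces of invariant differential operators on an affine symmetric space}, Invent. Math. \textbf{57} (1980).

\bibitem{Sa} C. Sabbah, \emph{Proximit\'e \'evanescente. II}, Compositio Math. \textbf{64} (1987).

\end{thebibliography}

\end{document}
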